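\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsfonts, times}
\newcommand{\Ex}{{\mathbb{E}}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\drec}{d_{\rm rec}}
\newcommand{\dcond}{d_{\rm cond}}
\newcommand{\dks}{d_{\rm KS}}
\newcommand{\av}[1]{\langle #1 \rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}{{\bf Proof:}}{\hfill\rule{2mm}{2mm}\medskip}

\title{A monotonicity method for comparing reconstruction and condensation thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A reversible Markov chain defines a broadcast process on a Poisson
tree and a block model on a sparse random graph. As the mean degree
grows, the root of the tree becomes reconstructible at a threshold
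$\drec$, and the communities of the graph become detectable at the
condensation threshold $\dcond$. Both are at most the Kesten--Stigum
bound $\dks$. We show that for every chain $\drec<\dcond$, unless both
are equal to $\dks$. In particular, the phase that physicists predict
between reconstruction and condensation exists for $q$-colorings of
random graphs for every $q\ge4$.

We also show that, at a fixed signal-to-noise ratio, a disassortative
block model can only become easier as it gets sparser. As an
application we prove the conjecture of Ricci-Tersenghi, Semerjian and
Zdeborov\'a that the antiferromagnetic four-state model has a critical
degree $d^*$: the Kesten--Stigum bound is the detection threshold above
$d^*$, and it is not the detection threshold below $d^*$. We show that
$d^*$ is at least the predicted value $22.269..$, but we do not prove
equality.
\end{abstract}

\newpage

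\section{Introduction}

A sparse random graph looks locally like a tree, and much of what is
known about inference and constraint satisfaction on such graphs comes
from the reconstruction problem on that tree. Three thresholds for the
mean degree $d$ play a role. Above $\drec$, the distant levels of the
tree carry information about the root. Above $\dcond$, a random graph
with a planted configuration carries information about this
configuration. Above the Kesten--Stigum bound $\dks$, both kinds of
information can be extracted by linear methods. One always has
$$\drec\le\dcond\le\dks .$$
See \cite{KS66, MM06, Sly11, MSS23} for the tree and
\cite{DKMZ11, AS18, CKPZ18, MSS24} for the graph.

For the $q$-state Potts model, the three thresholds have now been shown
to coincide at all degrees when $q=3$ \cite{OAI3} and in the
ferromagnetic case $q=4$ \cite{OAI4}. Much less is known when they do
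not coincide. In that case $\drec$ and $\dcond$ are defined by
equations for distributions over probability vectors, and no closed
form is expected for either. Our contribution is two general theorems
that compare such thresholds without locating them.

The first, Theorem \ref{thm:gap}, says that for every reversible
channel
$$\drec<\dks \quad\text{implies}\quad \drec<\dcond .$$
In the physics picture \cite{MM06, KMRSZ07}, the interval
$(\drec,\dcond)$ is the clustered phase, in which the Gibbs measure
splits into exponentially many states. The interval was known to be
non-empty when separate estimates of its two ends happen to be far
enough apart, as they are for colorings with many colors
\cite{Sly09, BCHRV16}. We show that it is non-empty whenever the
Kesten--Stigum bound is not tight on the tree. One consequence concerns
the standard proof that detection is impossible, which is a reduction
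to non-reconstruction \cite{MSS23}. This proof gives the exact
threshold only when that threshold is $\dks$.

The second, Theorem \ref{thm:compare}, compares different channels. For
the Potts channel with second eigenvalue $\lambda<0$, it says that the
critical signal-to-noise ratio $\lambda^2\dcond$ is non-increasing in
$|\lambda|$. It also says that this channel has the smallest
condensation threshold among all symmetric matrices of its size with
the same Kesten--Stigum bound.

We apply these theorems to the antiferromagnetic Potts model with
$q=4$, where the answer depends on the degree. Ricci-Tersenghi,
Semerjian and Zdeborov\'a \cite{RSZ19} made three predictions about
detection with three and four communities, which are stated as a
three-part conjecture in \cite{MSS23}. Parts I and II are settled by
\cite{OAI3, OAI4}. Part III asserts that for $q=4$ and $\lambda<0$
there is a critical degree $d^*$, such that the Kesten--Stigum bound
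can be beaten for $d<d^*$ and not for $d>d^*$. Abbe and Sandon
\cite{AS18} showed that it can be beaten for some small degrees.
Mossel, Sly and Sohn \cite{MSS23} showed that it cannot be beaten for
very large degrees, and that on the tree it can be beaten for
$d<22.269..$. In Theorem \ref{thm:four} we prove that $d^*$ exists and
that $d^*\ge22.269..$. The further prediction of \cite{RSZ19} that this
is the exact value remains open, as does the existence of a single
critical degree on the tree.

The proof of the first theorem starts from the {\it surveys} of
Bhatnagar and Maneva \cite{BM11}, which give an order on distributions
that is preserved by the tree recursion. We show that the Bethe
functional increases along every orbit that decreases in this order.
The idea of following a potential along an ordered orbit comes from
coding theory, where it is used for binary symmetric channels
\cite{KYMP14}. The proof of the second theorem is an interpolation
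between two graphs. Its sign is controlled by an expansion in replicas,
as in the work of Franz and Leone \cite{FL03} and of Guerra and
Toninelli \cite{GT04}.

Section \ref{sec:defs} defines the thresholds and relates the graph to
the fixed points of the tree recursion. Sections \ref{sec:surveys} and
\ref{sec:compare} contain the two general theorems. Section
\ref{sec:potts} treats the Potts model and compares the results with
earlier ones.

\section{Reconstruction on trees and on graphs}
\label{sec:defs}

Let $M$ be a Markov chain on $\{1,\dots,q\}$ that is reversible with
respect to a positive distribution $\pi$. Zero entries are allowed. We
write
$$\psi(a,b):=\frac{M_{a,b}}{\pi_b}=1+\sum_{i=1}^{q-1}\lambda_i\phi_i(a)\phi_i(b),$$
where $1,\phi_1,\dots,\phi_{q-1}$ is an orthonormal basis of $L^2(\pi)$
consisting of eigenfunctions of $M$. We assume that
$\lambda_*:=\max_i|\lambda_i|>0$, and we set $\dks:=\lambda_*^{-2}$.
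For probability vectors $\eta$ and $\zeta$ let
$m_i(\eta):=\sum_a\eta_a\phi_i(a)$ and
$$\ell_\eta(a):=\sum_b\psi(a,b)\eta_b,\qquad
Z_e(\eta,\zeta):=\sum_{a,b}\psi(a,b)\eta_a\zeta_b
=1+\sum_i\lambda_im_i(\eta)m_i(\zeta).$$

Let $\cP$ be the set of distributions over probability vectors that
have mean $\pi$. It is compact in the weak topology. Given $P\in\cP$,
take a Poisson($d$) number of independent samples $\eta_1,\eta_2,\dots$
from $P$, and put
\begin{equation}\label{eq:Z}
L(a):=\prod_j\ell_{\eta_j}(a),\qquad Z:=\sum_a\pi_aL(a).
\end{equation}
Write $\pi L$ for the vector with entries $\pi_aL(a)$. We define
$T_dP\in\cP$ by
\begin{equation}\label{eq:T}
\int g\;d(T_dP)=\Ex\left[Z\,g(\pi L/Z)\right].
\end{equation}

Now broadcast a value with law $\pi$ through the channel $M$, from the
root of a Galton--Watson tree with Poisson($d$) offspring. The
posterior at the root, given the tree and the values at level $n$, has
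law $T_d^nP_0$ \cite{MM06, BM11}. Here $P_0$ puts mass $\pi_a$ on the
$a$-th basis vector.

\begin{definition}
{\em Non-reconstruction} holds if $T_d^nP_0\to\delta_\pi$. The {\em
reconstruction threshold} $\drec$ is the supremum of the values of $d$
for which it holds.
\end{definition}

Non-reconstruction holds for all $d<\drec$, and $1\le\drec\le\dks$
\cite{KS66}.

In the {\it block model} on $n$ vertices, the labels
$\sigma_1,\dots,\sigma_n$ are independent with law $\pi$. Each ordered
pair $(u,v)$ then receives an independent Poisson number of edges with
mean $d\psi(\sigma_u,\sigma_v)/(2n)$. Only the graph $G$ is observed.
The {\it null model} is the same with $\psi$ replaced by $1$. Let
$D_n(d)$ be the relative entropy of the law of $G$ with respect to the
null model.

\begin{definition}
The {\em condensation threshold} is $\dcond:=\sup\{d: D_n(d)=o(n)\}$.
\end{definition}

Put $\Lambda(z):=z\log z$ and $h(z):=\Lambda(z)-z+1$. Think of $d$ as
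time, with edges arriving as it grows. Given the current graph, the
pair $(u,v)$ receives an edge at rate $Z_{uv}/(2n)$, where
$Z_{uv}:=\Ex[\psi(\sigma_u,\sigma_v)\mid G]$. In the null model the
rate is $1/(2n)$. Hence
\begin{equation}\label{eq:deriv}
D_n'(d)=\frac1{2n}\sum_{u,v}\Ex\,h(Z_{uv}).
\end{equation}
The right-hand side is non-decreasing in $d$ by Jensen's inequality.
So $\dcond$ is the point at which $G$ begins to carry information about
$\psi(\sigma_u,\sigma_v)$ for a typical pair. The usual block model,
which is a simple graph, can be coupled to ours with $O(1)$ differing
edges on average, and gives the same value of $\dcond$. This value is
the threshold for {\it detection}, that is, for finding a partition
correlated with the labels by any algorithm \cite{CKPZ18, MSS24}. It is
at most $\dks$ \cite{AS18}.

The graph is linked to the tree by the {\it Bethe functional}
$$\cB_d(P):=\Ex\,\Lambda(Z)-\frac d2J(P,P),\qquad
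J(P,Q):=\iint\Lambda(Z_e(\eta,\zeta))\,P(d\eta)\,Q(d\zeta).$$
We have $\cB_d(\delta_\pi)=0$. Both $T_dP$ and $\cB_d(P)$ are jointly
continuous in $(d,P)$, and the formulas remain continuous when the mean
of $P$ is not $\pi$.

The next bound follows from the scheme of Aizenman, Sims and Starr
\cite{ASS03} together with pinning, as in \cite{CKPZ18}. For two
communities see also \cite{DM24}. We give the proof because we need
general channels and a maximum over fixed points only.

\begin{theorem}\label{thm:cavity}
For every $d>0$,
$$\limsup_{N\to\infty}\frac{D_N(d)}{N}\le\max\{\cB_d(P): P\in\cP,\ T_dP=P\}.$$
\end{theorem}

\begin{proof}
Let $G_{n,r}$ be the model on $n$ vertices with mean $r\psi/2$ for each
ordered pair. Let $D(n,r,\theta)$ be its relative entropy with respect
to the null model, conditional on $\sigma_1,\dots,\sigma_\theta$. The
conditioning changes the relative entropy by at most $\theta\log q$.
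Choose $n$ uniformly from $\{1,\dots,N-1\}$, choose $\theta$ uniformly
from $\{1,\dots,\lceil\sqrt N\rceil\}$, and put $r=d/(n+1)$.
Telescoping gives
\begin{equation}\label{eq:tele}
\frac{D_N(d)}N=\Ex\left[D(n+1,r,\theta)-D(n,r,\theta)\right]
-\Ex\left[D(n,d/n,\theta)-D(n,r,\theta)\right]+o(1).
\end{equation}
By the chain rule, each difference is the conditional relative entropy
of a set of new edges. The differences are bounded, so we may ignore
the case $n\le N^{3/4}$.

Let $\cG=(G_{n,r},\sigma_1,\dots,\sigma_\theta)$. Let $\eta_u$ be the
posterior of $\sigma_u$ given $\cG$, and let
$P=\frac1n\sum_u\delta_{\eta_u}$. The mean of $P$ tends to $\pi$ in
probability. Put
$H_t=H(\sigma_{t+1}\mid G_{n,r},\sigma_1,\dots,\sigma_t)$. By
exchangeability,
$$I(\sigma_{\theta+j};\sigma_{\theta+1},\dots,\sigma_{\theta+j-1}\mid\cG)
=H_\theta-H_{\theta+j-1},$$
and the average of this over $\theta$ is at most $j\log q/\sqrt N$. By
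Pinsker's inequality, the joint posterior of any fixed number of
uniformly chosen vertices is within $o(1)$ of the product of its
marginals, in expected total variation.

In the null model the new edges are Poisson in number and have uniform
endpoints. In the first difference they join the vertex $n+1$ to the
old vertices and have mean $d+o(1)$. In the second they join pairs of
old vertices and have mean $d/2+o(1)$. Given the labels, their
likelihood ratio is the product of $\psi$ over the new edges, times a
factor that accounts for the change in the total mean. This factor is
bounded and tends to $1$ in probability, because
$\sum_b\pi_b\psi(a,b)=1$.

Now average over the posterior. In the first case the likelihood ratio
given $\cG$ is $Z+o(1)$, with $Z$ built from $P$ as in \eqref{eq:Z}. In
the second it is $\prod Z_e(\eta_u,\eta_v)+o(1)$, where the factors are
independent and have mean $1+o(1)$. With $j$ new edges, all these
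ratios are at most $C^{j+1}$ for a constant $C$. We may therefore take
expectations of $\Lambda$, and \eqref{eq:tele} becomes
$$D_N(d)/N=\Ex\,\cB_d(P)+o(1).$$

It remains to show that every limit in law of $P$ is almost surely a
fixed point. Let $\eta^+_u$ and $P^+$ be the posteriors and their
empirical distribution after the vertex $n+1$ is added. In the block
model the likelihood ratio is bounded away from zero in probability.
Bayes' rule and the factorization above thus give
$\eta^+_{n+1}=\pi L/Z+o(1)$. They also give $\eta_w^+=\eta_w+o(1)$ for
a uniformly chosen $w$, so $P^+-P\to0$. The unpinned vertices are
exchangeable. Hence, for continuous functions $\Phi$ and $g$,
$$\Ex\Big[\Phi(P)\int g\,dP\Big]
=\Ex\left[\Phi(P^+)\,g(\eta^+_{n+1})\right]+o(1)
=\Ex\Big[\Phi(P)\int g\,d(T_dP)\Big]+o(1).$$
The choice $\Phi(P)=\int g\,d(P-T_dP)$ completes the proof.
\end{proof}

\section{Surveys and the Bethe functional}
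\label{sec:surveys}

We first explain the idea. By Theorem \ref{thm:cavity}, condensation
requires a fixed point with a positive Bethe value. Take a non-trivial
fixed point at $d=\drec$, lower $d$ slightly, and iterate the
recursion. The orbit loses information at every step and converges to
$\delta_\pi$, where the Bethe value is zero. We will see that the value
never decreases along the way. If $\drec<\dks$, the orbit must also
make one step whose size is bounded below, however close $d$ is to
$\drec$. So the fixed point had a strictly negative value, and $d$ has
to increase by a definite amount before a positive value can appear.

\subsection{Definitions}

For $P,Q\in\cP$ we say that $Q$ is a {\it survey} of $P$, and write
$P\preceq Q$, if there is a coupling of $\eta\sim P$ and $\eta'\sim Q$
with $\Ex[\eta'\mid\eta]=\eta$. For finite supports this is the notion
of \cite{BM11}. By Strassen's theorem \cite{Str65}, $P\preceq Q$ if and
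only if $\int g\,dP\le\int g\,dQ$ for every continuous convex $g$. The
relation is therefore closed, and it is preserved by mixtures. Every
$P$ satisfies $\delta_\pi\preceq P\preceq P_0$.

An {\it increment} is a signed measure $Q-P$ with $P\preceq Q$. The
increments form a compact set. We measure size by
$$y(P):=\int\sum_i\lambda_i^2m_i(\eta)^2\,P(d\eta).$$
Let $T^{(j)}$ be the map \eqref{eq:T} with exactly $j$ samples, so that
$T_d=\sum_je^{-d}\frac{d^j}{j!}T^{(j)}$. The map $T^{(1)}$ sends the
law of $\eta$ to the law of $\eta M$. We extend $y$ and $T^{(1)}$
linearly, and $J$ bilinearly, to signed measures.

\subsection{Properties of the recursion}

The first property is due to \cite{BM11} in the case of finite
supports.

\begin{theorem}\label{thm:mono}
If $P\preceq Q$, then $T^{(j)}P\preceq T^{(j)}Q$ for every $j$, and
$T_dP\preceq T_{d'}Q$ for $d\le d'$.
\end{theorem}

\begin{proof}
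If $g$ is convex, then $Zg(\pi L/Z)$ is convex in $L$, and $L$ is
affine in each sample. Replacing the samples one at a time gives the
first statement. A sample equal to $\pi$ has no effect on $L$, so the
same argument gives $T^{(j)}P\preceq T^{(j+1)}P$. The second statement
follows.
\end{proof}

The form $J$ is not positive semidefinite for a general channel. It is,
however, non-negative on pairs of increments.

\begin{theorem}\label{thm:pos}
If $\alpha$ and $\beta$ are increments, then $J(\alpha,\beta)\ge0$. If
moreover $y(\alpha)>0$, then $J(\alpha,T^{(1)}\alpha)>0$.
\end{theorem}

\begin{proof}
Let $(\eta^0,\eta^1)$ and $(\zeta^0,\zeta^1)$ be independent couplings
for $\alpha$ and $\beta$, as in the definition of a survey. Put
$Z_{st}=Z_e(\eta^s,\zeta^t)$. Each $Z_{st}$ is a conditional
expectation of $Z_{11}$, and so it is almost surely positive where
$Z_{11}$ is. Let $S=Z_{10}Z_{01}/Z_{00}$, with $S=0$ when $Z_{00}=0$.
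Given $(\eta^0,\zeta^0)$, the variables $Z_{10}$ and $Z_{01}$ are
independent with mean $Z_{00}$. Thus $\Ex S=\Ex Z_{11}=1$, and
$$J(\alpha,\beta)
=\Ex\left[\Lambda(Z_{11})-\Lambda(Z_{10})-\Lambda(Z_{01})+\Lambda(Z_{00})\right]
=\Ex\left[Z_{11}\log\frac{Z_{11}}S\right]\ge0 .$$
Equality implies that $Z_{11}Z_{00}=Z_{10}Z_{01}$ almost surely.

For $\beta=T^{(1)}\alpha$, take $\zeta^t=\tilde\eta^tM$, where
$(\tilde\eta^0,\tilde\eta^1)$ is an independent copy of
$(\eta^0,\eta^1)$. Then $Z_{st}=w(\eta^s)\cdot w(\tilde\eta^t)$, where
$$w(\eta)=(1,\lambda_1m_1(\eta),\dots,\lambda_{q-1}m_{q-1}(\eta)).$$
Suppose that $J(\alpha,\beta)=0$. By continuity, the identity
$Z_{11}Z_{00}=Z_{10}Z_{01}$ holds on the square of the support of the
coupling, and in particular on its diagonal. There it is the case of
equality in the Cauchy--Schwarz inequality for $w(\eta^0)$ and
$w(\eta^1)$. Both vectors have first coordinate $1$, so they are equal.
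Hence $y(\alpha)=0$.
\end{proof}

\begin{theorem}\label{thm:ascent}
Suppose that $T_dP\preceq P$, and let $\alpha=P-T_dP$. Then
$$\cB_d(T_dP)-\cB_d(P)\ge\tfrac12d^2e^{-d}\,J(\alpha,T^{(1)}\alpha)\ge0.$$
\end{theorem}

\begin{proof}
Let $Q_t=P-t\alpha$ for $0\le t\le1$. The samples in \eqref{eq:Z} form
a Poisson process with intensity $d\cdot Q_t$. An additional sample
$\eta$ multiplies $Z$ by $Z_e=Z_e(\eta,\pi L/Z)$, and
$$\Lambda(ZZ_e)-\Lambda(Z)=Z\Lambda(Z_e)+(Z_e-1)\Lambda(Z).$$
The last term is affine in $\eta$, so its integral against $\alpha$ is
zero. Therefore $\frac{\partial}{\partial t}\Ex\Lambda(Z)=-d\,J(\alpha,T_dQ_t)$, and
$$\frac{\partial}{\partial t}\cB_d(Q_t)=d\,J(\alpha,\,Q_t-T_dQ_t).$$
Next we write
$$Q_t-T_dQ_t=(1-t)\alpha+\sum_je^{-d}\frac{d^j}{j!}\left(T^{(j)}P-T^{(j)}Q_t\right).$$
Since $Q_t\preceq P$, each difference in the sum is an increment by
Theorem \ref{thm:mono}. By Theorem \ref{thm:pos}, every term
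contributes a non-negative amount to the derivative. We keep only the
term $j=1$, which equals $de^{-d}\,t\,T^{(1)}\alpha$, and integrate
over $t$.
\end{proof}

The last property is the stability of $\delta_\pi$ below the
Kesten--Stigum bound, which goes back to Janson and Mossel \cite{JM04}.

\begin{theorem}\label{thm:local}
For every $d_1<\dks$ there are $y_0>0$ and $0<\gamma<1$ such that
$y(T_dP)\le\gamma\,y(P)$ whenever $d\le d_1$ and $y(P)\le y_0$.
\end{theorem}

\begin{proof}
Write $y=y(P)$ and
$\Gamma_{ab}=\int(\ell_\eta(a)-1)(\ell_\eta(b)-1)\,P(d\eta)=O(y)$. Then
$$\Ex[L(a)L(b)]=e^{d\Gamma_{ab}},\qquad \sum_a\pi_a\Gamma_{aa}=y,\qquad
\sum_{a,b}\pi_a\pi_b\Gamma_{ab}=0.$$
It follows that $\Ex(Z-1)^2=O(y^2)$, and that
$V:=\sum_a\pi_a(L(a)-Z)^2$ has mean $dy+O(y^2)$. Also
$\sum_im_i(\pi L/Z)^2=V/Z^2$, which is at most $1/\min_a\pi_a$. Split
according to whether $Z\ge1-\delta$, and use Chebyshev's inequality.
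This gives
$$y(T_dP)\le\lambda_*^2\,\Ex[V/Z]\le\frac{d\lambda_*^2\,y}{1-\delta}+O_\delta(y^2).$$
We choose $\delta$ with $d_1\lambda_*^2<1-\delta$, and then take $y_0$
small.
\end{proof}

\subsection{Using surveys to separate the thresholds}

\begin{theorem}\label{thm:gap}
For every reversible channel, $\drec\le\dcond$. If $\drec<\dks$, then
$\drec<\dcond$.
\end{theorem}

\begin{proof}
If $d<\drec$, then $T_d^nP\to\delta_\pi$ for every $P$, because
$T_d^nP\preceq T_d^nP_0$. So $\delta_\pi$ is the only fixed point, and
$D_n(d)=o(n)$ by Theorem \ref{thm:cavity}.

Now suppose that $\drec=\dcond<\dks$. Take $y_0$ and $\gamma$ from
Theorem \ref{thm:local}, for some $d_1$ strictly between $\drec$ and
$\dks$. For each $d\in(\drec,d_1)$, Theorem \ref{thm:cavity} provides a
fixed point of $T_d$ with a positive Bethe value. This fixed point has
$y>0$, since $y(P)=0$ implies $T_dP=\delta_\pi$. By Theorem
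\ref{thm:local} it has $y>y_0$. Taking a limit along a sequence
$d\downarrow\drec$, we obtain $P\in\cP$ with
\begin{equation}\label{eq:limit}
T_{\drec}P=P,\qquad y(P)\ge y_0,\qquad \cB_{\drec}(P)\ge0 .
\end{equation}

Let $d<\drec$. By Theorem \ref{thm:mono} we have $T_dP\preceq P$, and
by induction each $\alpha_n=T_d^nP-T_d^{n+1}P$ is an increment. Since
$T_d^nP\to\delta_\pi$, there is a first $n$ with
$y(T_d^{n+1}P)\le y_0/2$. If $y(T_d^nP)>y_0$, then
$y(\alpha_n)\ge y_0/2$. Otherwise $y_0/2<y(T_d^nP)\le y_0$, and Theorem
\ref{thm:local} applies. In both cases
$$y(\alpha_n)\ge(1-\gamma)y_0/2 .$$
By Theorem \ref{thm:pos} and compactness, $J(\alpha,T^{(1)}\alpha)$ has
a positive minimum $c$ over the increments that satisfy this
inequality. The constant $c$ does not depend on $d$. Summing Theorem
\ref{thm:ascent} along the orbit gives
$$0=\cB_d(\delta_\pi)\ge\cB_d(P)+\tfrac12d^2e^{-d}c .$$
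Letting $d\uparrow\drec$ gives $\cB_{\drec}(P)<0$, which contradicts
\eqref{eq:limit}.
\end{proof}

\section{Comparing channels}
\label{sec:compare}

Multiplying all the eigenvalues $\lambda_i$ by $t$ multiplies $\dks$ by
$t^{-2}$. The next theorem shows that for a channel with no positive
$\lambda_i$, and for $t\le1$, it multiplies $\dcond$ by at least as
much. The signs of the eigenvalues may be changed as well.

\begin{theorem}\label{thm:compare}
Let $M$ and $M'$ have the same $\pi$ and the same eigenfunctions
$\phi_i$, with eigenvalues $\lambda_i$ and $\lambda_i'$. Suppose that
for some $0<t\le1$,
$$\lambda_i'\le0\quad\text{and}\quad|\lambda_i|\le t\,|\lambda_i'|\qquad(i=1,\dots,q-1).$$
Then $D_n^M(d)\le D_n^{M'}(t^2d)$ for all $n$ and $d$. In particular,
$\dcond(M')\le t^2\dcond(M)$.
\end{theorem}

\begin{proof}
For $0\le s\le1$, use the same labels to generate two conditionally
independent graphs. The first has channel $M$ and mean degree $(1-s)d$.
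The second has channel $M'$ and mean degree $st^2d$. Let $D(s)$ be the
relative entropy of the pair with respect to two independent null
graphs. Let $Z_{uv}$ and $Z'_{uv}$ be the posterior means of
$\psi(\sigma_u,\sigma_v)$ and $\psi'(\sigma_u,\sigma_v)$ given both
graphs. As in \eqref{eq:deriv},
\begin{equation}\label{eq:interp}
\frac{\partial D}{\partial s}=\frac d{2n}\,\Ex\sum_{u,v}\left(t^2h(Z'_{uv})-h(Z_{uv})\right).
\end{equation}

We have $\sum_i|\lambda_i'|\phi_i(a)^2=1-\psi'(a,a)\le1$. By the
Cauchy--Schwarz inequality, $|\psi-1|\le1$ and $|\psi'-1|\le1$. We may
therefore use the expansion
$$h(z)=\sum_{k\ge2}\frac{(1-z)^k}{k(k-1)},\qquad0\le z\le2 .$$
Let $\sigma^1,\dots,\sigma^k$ be independent samples from the
posterior, and let $\av{\cdot}$ denote the average over them. Then
$$\sum_{u,v}(1-Z_{uv})^k=\sum_{i_1,\dots,i_k}\ \prod_{j=1}^k(-\lambda_{i_j})\,
\Big\langle\Big(\sum_u\prod_{j=1}^k\phi_{i_j}(\sigma^j_u)\Big)^2\Big\rangle .$$
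The same formula holds for $Z'_{uv}$, with the same squares and with
the non-negative coefficients $\prod_j|\lambda'_{i_j}|$. Hence for
every $k\ge2$,
$$\sum_{u,v}(1-Z_{uv})^k\le t^k\sum_{u,v}(1-Z'_{uv})^k\le t^2\sum_{u,v}(1-Z'_{uv})^k .$$
So \eqref{eq:interp} is non-negative, and $D(0)\le D(1)$.
\end{proof}

\section{Application to the Potts model}
\label{sec:potts}

The Potts channel is $M_{a,b}=\lambda\mathbf 1[a=b]+(1-\lambda)/q$,
where $-1/(q-1)\le\lambda<1$ and $\lambda\ne0$. Here $\pi$ is uniform,
every $\lambda_i$ equals $\lambda$, and the $\phi_i$ may be any
orthonormal basis of the functions with mean zero. The channel is
antiferromagnetic when $\lambda<0$, and $\lambda=-1/(q-1)$ gives proper
colorings. We write
$$\kappa_q(\lambda):=\lambda^2\dcond\le1$$
for the critical signal-to-noise ratio.

\begin{corollary}\label{cor:mono}
The function $\kappa_q$ is non-decreasing on $[-1/(q-1),0)$. Moreover,
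every symmetric stochastic $q\times q$ matrix with
$\lambda_*\le1/(q-1)$ satisfies
$\lambda_*^2\dcond\ge\kappa_q(-\lambda_*)$.
\end{corollary}

\begin{proof}
For $\lambda'<\lambda<0$, apply Theorem \ref{thm:compare} with
$t=\lambda/\lambda'$. For the second statement, apply it with $t=1$ and
with $M'$ the Potts channel with eigenvalue $-\lambda_*$.
\end{proof}

We will use two earlier results. The first is stated in our
normalization of the Bethe functional.

\begin{claim}[\cite{CKPZ18}]\label{cl:ckpz}
If $-1/(q-1)<\lambda<0$, then $D_n(d)/n\to\sup_{P\in\cP}\cB_d(P)$.
Detection is possible for $d>\dcond$ and impossible for $d<\dcond$.
\end{claim}

\begin{claim}[\cite{MSS23}]\label{cl:mss}
For $q=4$ there is $d_0<\infty$ such that non-reconstruction holds
whenever $d\ge d_0$ and $d\lambda^2\le1$.
\end{claim}

In the other direction we construct a distribution with a positive
Bethe value. Its moments are those suggested by the expansion of the
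recursion in \cite{RSZ19}.

\begin{theorem}\label{thm:expand}
Let $q=4$ and $-1/3<\lambda<-7/(18+\sqrt{226})$. Then
$\kappa_4(\lambda)<1$.
\end{theorem}

\begin{proof}
By Claim \ref{cl:ckpz} and continuity in $d$, it is enough to find $P$
with $\cB_d(P)>0$ at $d=\lambda^{-2}$. Identify the colors with
$\{\pm1\}^2$, and let $\phi_1,\phi_2$ and $\phi_3=\phi_1\phi_2$ be the
non-trivial characters. Put
$$\tau=\frac3{1-\lambda},\qquad\rho=\frac1{1-\lambda^2}.$$
Start from the law on $\mathbb R^3$ that is uniform on the sphere of
radius $\sqrt{5\rho}$ with probability $3/(5\rho)$, and is $0$
otherwise. For small $\varepsilon>0$, let $\xi$ have density
$1+\omega\sqrt\varepsilon\,\xi_1\xi_2\xi_3$ with respect to this law,
and let $m=\sqrt\varepsilon\,\xi$. A monomial in $m$ has mean zero
unless its three exponents have the same parity. For a suitable
constant $\omega$, and for $i\ne j$,
$$\Ex m_i^2=\varepsilon,\qquad\Ex m_1m_2m_3=\tau\varepsilon^2,\qquad
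\Ex m_i^2m_j^2=\rho\varepsilon^2,\qquad\Ex m_i^4=3\rho\varepsilon^2 .$$
Let $u=\sum_im_i\phi_i$, and let $P$ be the law of the probability
vector $(1+u)/4$. We use the expansion
\begin{equation}\label{eq:taylor}
\Lambda(1+z)=z+\frac{z^2}2-\frac{z^3}6+\frac{z^4}{12}+O(|z|^5),
\end{equation}
which holds uniformly for $z\ge-1$.

For the edge term, $Z_e=1+\lambda\,m\cdot m'$ with $m'$ an independent
copy of $m$. The first four moments of $m\cdot m'$ are $0$,
$3\varepsilon^2$, $6\tau^2\varepsilon^4$ and $45\rho^2\varepsilon^4$.
Hence
\begin{equation}\label{eq:edge}
\frac d2J(P,P)=\frac34\varepsilon^2+
\left(-\frac{\lambda\tau^2}2+\frac{15\lambda^2\rho^2}8\right)\varepsilon^4+O(\varepsilon^5).
\end{equation}

For the vertex term, let $\av{\cdot}$ now denote the average over
independent uniform colors $a_1,\dots,a_k$. Since the number of samples
is Poisson and $d\lambda^2=1$,
$$\Ex Z^k=\Big\langle\exp\sum_{S\subseteq\{1,\dots,k\},\ |S|\ge2}N_S\Big\rangle,
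\qquad N_S:=\lambda^{|S|-2}\,\Ex\prod_{s\in S}u(a_s).$$
Expand the exponential. By inclusion and exclusion, $\Ex(Z-1)^k$ is the
sum of the terms whose sets cover $\{1,\dots,k\}$. A term in which some
index is covered exactly once has average zero. Since
$N_S=O(\varepsilon^{|S|/2})$, it follows that
$\Ex(Z-1)^k=O(\varepsilon^k)$. The case $k=6$ gives
$\Ex|Z-1|^5=O(\varepsilon^5)$.

With $c=\lambda\tau$ and $b=\lambda^2\rho$ we have
$N_{12}=\varepsilon A_{12}$, $N_{123}=c\varepsilon^2C$ and
$N_{1234}=b\varepsilon^2F$, where
\begin{eqnarray*}
A_{st}&=&\sum_i\phi_i(a_s)\phi_i(a_t)\ =\ 4\cdot\mathbf 1[a_s=a_t]-1,\\
C&=&\sum_{i,j,l\ \text{distinct}}\phi_i(a_1)\phi_j(a_2)\phi_l(a_3),\\
F&=&A_{12}A_{34}+A_{13}A_{24}+A_{14}A_{23}.
\end{eqnarray*}
The average of $A_{12}A_{23}$ over $a_2$ is $A_{13}$, and
$$\av{A_{12}^2}=3,\quad\av{A_{12}^3}=6,\quad\av{A_{12}^4}=21,\quad
\av{CA_{12}A_{13}}=\av{C^2}=6,\quad\av{F^2}=45 .$$
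Up to errors $O(\varepsilon^5)$ we obtain
\begin{eqnarray*}
\Ex(Z-1)^2&=&\tfrac32\varepsilon^2+\varepsilon^3+\tfrac78\varepsilon^4,\\
\Ex(Z-1)^3&=&3\varepsilon^3+\left(9+\tfrac{27}4+18c+3c^2\right)\varepsilon^4,\\
\Ex(Z-1)^4&=&\left(9+\tfrac{27}4+45b+\tfrac{45}2b^2\right)\varepsilon^4 .
\end{eqnarray*}
To check this, view $A_{st}$ as an edge. The terms for $k=3$ come, in
order, from the triangle, the triangles with one doubled edge, the
pairs of doubled edges, $C$ with two distinct edges, and $C^2$. The
terms for $k=4$ come from the $4$-cycles, the doubled perfect
matchings, $F$ with a perfect matching, and $F^2$. By
\eqref{eq:taylor},
$$\Ex\Lambda(Z)=\frac34\varepsilon^2+
\left(-\frac78-3c-\frac{c^2}2+\frac{15b}4+\frac{15b^2}8\right)\varepsilon^4+O(\varepsilon^5).$$
Subtracting \eqref{eq:edge} and inserting the values of $\tau$ and
$\rho$ gives
$$\lim_{\varepsilon\to0}\frac{\cB_d(P)}{\varepsilon^4}
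=-\frac78-\frac{9\lambda}{2(1-\lambda)}+\frac{15\lambda^2}{8(1-\lambda^2)}
=-\frac{7+36\lambda+14\lambda^2}{8(1-\lambda^2)} .$$
The roots of the numerator are $-7/(18\pm\sqrt{226})$, so the limit is
positive in the stated range.
\end{proof}

For $q=4$ and $\lambda<0$ we have $\dks\ge9$, so $d\ge9$ is the range
of degrees in which the Kesten--Stigum bound can be reached.

\begin{theorem}\label{thm:four}
Let $q=4$. There is a number $d^*$ with
$$\left(\frac{18+\sqrt{226}}7\right)^2=22.269..\le d^*<\infty$$
such that the following hold.
\begin{enumerate}
\item If $\lambda<0$ and $\lambda^{-2}<d^*$, then $\drec<\dcond<\dks$.
\item If $\lambda<0$ and $\lambda^{-2}>d^*$, then $\dcond=\dks$.
\item If $9\le d<d^*$, detection is possible for some $\lambda<0$ with
$d\lambda^2<1$.
\item If $d\ge d^*$, detection is impossible for every $\lambda<0$ with
$d\lambda^2<1$.
\end{enumerate}
\end{theorem}

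\begin{proof}
Let $\lambda_c=\sup\{\lambda<0:\kappa_4(\lambda)<1\}$. By Theorem
\ref{thm:expand}, $\lambda_c\ge-7/(18+\sqrt{226})$. By Claim
\ref{cl:mss} and the inequality $\drec\le\dcond$, we have
$\lambda_c\le-d_0^{-1/2}$. Put $d^*=\lambda_c^{-2}$. By Corollary
\ref{cor:mono}, $\kappa_4<1$ on $[-1/3,\lambda_c)$ and $\kappa_4=1$ on
$(\lambda_c,0)$. Together with Theorem \ref{thm:gap}, this proves the
first two statements. The fourth follows from the second and Claim
\ref{cl:ckpz}.

For the third, fix $\bar\lambda$ with
$-d^{-1/2}<\bar\lambda<\lambda_c$. If $\lambda$ is slightly larger than
$-d^{-1/2}$, then
$\kappa_4(\lambda)\le\kappa_4(\bar\lambda)<d\lambda^2<1$. Hence
$\dcond<d$, and Claim \ref{cl:ckpz} applies.
\end{proof}

The same number $d^*$ governs all balanced models with four
communities, including those that are not of Potts type.

\begin{corollary}\label{cor:sym}
We have $\dcond=\dks$ for every symmetric stochastic $4\times4$ matrix
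with $\dks>d^*$, and for every symmetric stochastic $3\times3$ matrix
with $\dks\ge4$.
\end{corollary}

\begin{proof}
Apply the second part of Corollary \ref{cor:mono}. For $q=4$ use
Theorem \ref{thm:four}. For $q=3$ use the result of \cite{OAI3} that
non-reconstruction holds on the Poisson tree whenever
$d\lambda^2\le1$, which gives $\kappa_3=1$.
\end{proof}

For proper colorings, $\dcond$ is also the degree beyond which the
number of colorings of the Erd\H os--R\'enyi graph falls exponentially
below its mean given the number of edges \cite{CKPZ18, CKM20}.

\begin{corollary}\label{cor:col}
For proper $q$-colorings, $\drec<\dcond<(q-1)^2$ for every $q\ge4$.
\end{corollary}

\begin{proof}
The case $q=4$ is part of Theorem \ref{thm:four}. For $q\ge5$, the
first moment bound gives $\dcond\le(2q-1)\log q<(q-1)^2$, as observed
in \cite{BMNN16}. Theorem \ref{thm:gap} then applies.
\end{proof}

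The condition $q\ge4$ cannot be weakened, since all three thresholds
equal $4$ when $q=3$ \cite{OAI3}.

\begin{table}[t]
\centering
\begin{tabular}{|p{3.2cm}|p{4.6cm}|p{3.6cm}|}
\hline
Channel & Earlier results & This paper\\
\hline
$q=4$, $\lambda<0$, \newline $\lambda^{-2}<d^*$ &
$\drec<\dks$ if $\lambda^{-2}<22.269..$ \cite{MSS23}; $\dcond<\dks$ for some $\lambda$ \cite{AS18} &
$\drec<\dcond<\dks$\\
\hline
$q=4$, $\lambda<0$, \newline $\lambda^{-2}>d^*$ &
$\drec=\dcond=\dks$ for small $|\lambda|$ \cite{MSS23} &
$\dcond=\dks$\\
\hline
$q\ge5$, any $\lambda$ & $\drec<\dks$ \cite{Sly11, MSS23} & $\drec<\dcond$\\
\hline
colorings, $q\ge4$ & $\drec<\dcond$ for large $q$ \cite{Sly09, BCHRV16} &
$\drec<\dcond$ for all $q\ge4$\\
\hline
\end{tabular}
\caption{The order of the thresholds for the Potts model with Poisson degrees.}
\label{table:comp}
\end{table}

Table \ref{table:comp} compares these results with earlier ones. The
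third row combines Theorem \ref{thm:gap} with the result of
\cite{MSS23} that the Kesten--Stigum bound is not tight on Poisson
trees when $q\ge5$. That result is stated for fixed $d$ and varying
$\lambda$. It gives $\drec<\dks$, because reconstruction with
parameters $(d,s\lambda)$, where $0<s<1$, implies reconstruction with
parameters $(sd,\lambda)$.

By Corollary \ref{cor:mono}, the remaining prediction $d^*=22.269..$
would follow from a single inequality: that $\cB_d\le0$ on $\cP$ at
$\lambda=-7/(18+\sqrt{226})$ and $d=\lambda^{-2}$. We have not proved
this inequality.

\end{document}
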